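\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\bO}{\mathbf O}
\newcommand{\tO}{\widetilde{\mathbf O}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
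\newcommand{\bM}{\mathbf M}
\newcommand{\bI}{\mathbf I}
\newcommand{\Higgs}{\mathbf{Higgs}}
\newcommand{\Prym}{\mathbf{Prym}}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\uL}{\underline\Lambda}
\newcommand{\te}{\tilde e}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\df}{def}

\title[Generic Hitchin fibers and special orbits in all types]{Generic fibers of residually nilpotent Hitchin systems and special orbits in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple group, we determine the generic fibers of the Hitchin system with residue in a nilpotent orbit, or in a cover of one. We prove that an orbit is special if and only if, after passing to covers, its Hitchin system has a Langlands dual system of the same kind. In types A, D and E, the self-dual systems are exactly those of special orbits and of their covers dominated by Lusztig's cover. We also find the degree of the true base of every parabolic Hitchin system over its Hitchin image. This extends to all types the theorems of Wang, Wen and Wen on generic fibers for $\SO_{2n}$.
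\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The generic Hitchin fibers of Langlands dual groups are torsors over dual abelian varieties \cite{HT03,DP12}. The work of Gukov and Witten \cite{GW10} raises the question of what remains true when the Higgs field has a pole with residue in a nilpotent orbit. For parabolic Hitchin systems, the components of a generic fiber are known to be abelian varieties \cite{BKV19,Wan20}, and the Hitchin image is known for classical groups and $G_2$ \cite{BK18}. On physical grounds, Chacaltana, Distler and Tachikawa \cite{CDT13} predicted that the true base is a cover of this image governed by Lusztig's canonical quotient; see also \cite{BDDP23}.

The closest earlier results are due to Wang, Wen and Wen. They treated types B and C in \cite{WWW24}. In \cite{WWW25} they proved the following for $\SO_{2n}$.
\begin{itemize}
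\item For any nilpotent orbit, the generic fiber is a torsor over an abelian variety, and the natural polarization makes it self-dual exactly when the orbit is special.
\item For a parabolic subgroup $P$, the true base is an affine space of degree $\deg\mu_P$ over the Hitchin image, and the generic fibers over it are self-dual. Here $\mu_P$ is the moment map of $T^*(G/P)$.
\end{itemize}
Their arguments factor the characteristic polynomial in the standard representation, and so are confined to classical groups. We settle the questions on fibers, degrees and duality for all simple groups.

Let $G$ be a simple complex group, $\Sigma$ a smooth projective curve of genus $g\ge2$ with canonical bundle $\omega$, and $x\in\Sigma$. Let $\bM$ be the moduli space of semistable $G$-Higgs bundles $(E,\theta)$ of a fixed topological type, with $\theta\in H^0(\ad E\otimes\omega(x))$. Its Hitchin map $\bM\to\bH$ is proper \cite{Fal93,Sch08}. Let $\bM^s$ be the stable locus with automorphism group $Z(G)$.

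Let $\bO\ne0$ be a nilpotent orbit. By a \emph{cover} $\tO\to\bO$ we mean a connected finite cover that is equivariant for the adjoint group. Let $\bM^s_{\tO}$ parametrize points of $\bM^s$ together with a lift of the residue to $\tO$. This variety is irreducible (Lemma~\ref{lem:generic}). We define $\Higgs_{\tO}$ by normalizing the closure of $\bM^s_\bO\subset\bM$ in the function field of $\bM^s_{\tO}$. The Stein factorization of its Hitchin map is
\[
\Higgs_{\tO}\longrightarrow\bA_{\tO}:=\Spec\CC[\Higgs_{\tO}]\longrightarrow\bH_\bO\subset\bH ,
\]
where $\bH_\bO$ is the image. Following \cite{WWW25}, we call $\bA_{\tO}$ the \emph{Coulomb Hitchin base}, or true base.

If $\bO$ is the Richardson orbit of $P\ne G$ and $\tO=\mu_P^{-1}(\bO)$, the generic fibers are those of the strongly parabolic Hitchin system, for any weights. We then write $\bA_P$ for $\bA_{\tO}$.

\subsection{Main results}

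Let $w$ be a Weyl group element in the Kazhdan--Lusztig class $\KL(\bO)$. For a rational cocharacter $\nu$, let $G_\nu$ be the connected centralizer of $\exp(2\pi i\nu)$. The basic invariant in this paper is
\begin{equation}\label{eq:N}
N_\bO=\{(1-w)\nu\mid w\in\KL_{G_\nu}(\bO')\text{ for some nilpotent $G_\nu$-orbit }\bO'\subset\bO\}.
\end{equation}
We show that $N_\bO$ is a lattice with a homomorphism $\rho$ to the component group $A(\bO)$. So it acts on a fiber of $\tO\to\bO$, and we write $N_{\te}$ for the stabilizer of a point $\te$. Each such lattice $N$ defines an explicit abelian variety $\Prym_a(N)$, isogenous to the Prym variety of the normalized cameral curve of $a$ (Definition~\ref{def:prym}).

\begin{theorem}\label{thm:A}
For general $a\in\bH_\bO$, the components of the fiber of $\Higgs_{\tO}$ over $a$ correspond to the $N_\bO$-orbits on a fiber of $\tO\to\bO$. The component given by $\te$ is a torsor over $\Prym_a(N_{\te})$. In particular, $\bA_\bO$ is the normalization of $\bH_\bO$.
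\end{theorem}

An invariant form identifies the Hitchin bases and the cameral curves of $G$ and of its Langlands dual $G^\vee$. We call two components of fibers, one for each group, \emph{dual} if the cup product is a perfect pairing between their period lattices. It then identifies each abelian variety with the dual of the other. This gives a geometric characterization of special orbits, valid in every type.

\begin{theorem}\label{thm:B}
For every simple $G$, the following are equivalent.
\begin{enumerate}
\item The orbit $\bO$ is special.
\item There are a nilpotent orbit $\bO^\vee\subset\g^\vee$ with $\bH_{\bO^\vee}=\bH_\bO$, and covers of $\bO$ and $\bO^\vee$, whose generic Hitchin fibers have a pair of dual components.
\end{enumerate}
\end{theorem}

In types A, D and E we have $\g^\vee=\g$. We call $\tO$ \emph{self-dual} if corresponding components of the generic fibers for $(G,\tO)$ and $(G^\vee,\tO)$ are dual. For $G=\SO_{2n}$ or $E_8$, this says that the natural polarization is principal.

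\begin{theorem}\label{thm:C}
Let $G$ be of type A, D or E.
\begin{enumerate}
\item A cover $\tO$ is self-dual if and only if $\bO$ is special and the monodromy of $\tO\to\bO$ factors through Lusztig's canonical quotient $\bar A(\bO)$.
\item If $\bO$ is special, then $\bar A(\bO)=A(\bO)/\rho(N_\bO)$. So for the Galois cover with group $A(\bO)$, the group $\bar A(\bO)$ acts simply transitively on the components of a generic fiber.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:D}
Let $P\ne G$ be a parabolic subgroup. The degree of $\bA_P$ over the Hitchin image, which is the number of components of a generic fiber, equals
\begin{enumerate}
\item $\deg\mu_P$ in types A, D and E, and there the components are self-dual;
\item $3$ if $G=F_4$ and the Levi factor of $P$ has type $B_2$;
\item $1$ in all other cases.
\end{enumerate}
\end{theorem}

In Theorem~\ref{thm:D}, types B and C are quoted from \cite{WWW24}, and type D recovers the result of \cite{WWW25}. We do not study here whether the bases are affine spaces.

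The proofs replace spectral curves by the lattice $N_\bO$. Section~\ref{sec:local} shows that it describes the local automorphisms of a generic Higgs bundle at $x$. Section~\ref{sec:global} turns duality of fibers into duality of lattices. In Section~\ref{sec:par} we deform the residue and find that, in simply laced types, parabolic induction preserves the degree of the polarization. These steps are uniform. Section~\ref{sec:special} uses the classification of nilpotent orbits and the known values of the Kazhdan--Lusztig map.

\section{Preliminaries}

In this section and the next, $G$ is connected reductive. Fix $T\subset B$ with Weyl group $W$, and put $\Lambda=X_*(T)$. Let $\Lambda_{sc}$ be the coroot lattice, and let $\Lambda_{ad}\subset\Lambda_\QQ$ be the subgroup on which all roots are integral. Let $\chi:\g\to\ft/W$ be the adjoint quotient and $\Delta$ the product of all roots, viewed as an invariant polynomial. Put $\cO=\CC[[t]]$, $\cK=\CC((t))$ and $K=G(\cO)$.

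\subsection{Nilpotent Orbits}\label{ss:orbits}

We write $A(\bO)$ for the component group of the centralizer of $e\in\bO$ in the adjoint group. Orbits have their Bala--Carter names, and Weyl group classes have their Carter names. General references are \cite{Car85,CM93}. We use the following facts.

\begin{itemize}
\item[(N1)] Induction preserves special orbits. A special orbit is either induced from a special orbit of a proper Levi subgroup, or is the Barbasch--Vogan dual of a distinguished orbit \cite[Appendix]{BV85}. In type E, the duals of distinguished orbits are among
\begin{gather*}
0,\ A_1,\ 2A_1,\ A_2,\ A_2+A_1,\ A_2+2A_1,\ 2A_2,\\
D_4(a_1),\ D_4(a_1)+A_1,\ D_4(a_1)+A_2,\ E_8(a_7).
\end{gather*}
\item[(N2)] In type E, a non-rigid orbit is induced by some birational generalized Springer map, except for $A_2+A_1$, $A_4+A_1$ in $E_7$ and $A_4+A_1$, $A_4+2A_1$ in $E_8$ \cite{Fu10}. These four are special. The rigid orbits are listed in \cite{dGE09}.
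\item[(N3)] The Dynkin index of an orbit, that is, of its $\mathfrak{sl}_2$-triple, is additive over commuting triples. For a partition $(\lambda_i)$ it is $\sum\binom{\lambda_i+1}{3}$ in $\mathfrak{sl}$ and $\mathfrak{sp}$, and half of this in $\mathfrak{so}$. It separates the orbits of $G_2$, and those of $F_4$.
\end{itemize}

\subsection{Kazhdan--Lusztig Map}\label{ss:KL}

Let $w\in W$ have order $r$, and put $\tau=t^{1/r}$. Let $T_w$ be the maximal torus of $G_\cK$ of type $w$. Its Lie algebra is
\[
\ft_w=\{\gamma\in\ft((\tau))\mid\gamma(e^{2\pi i/r}\tau)=w\gamma(\tau)\}.
\]
Let $\ft_w^0$ and $\ft_w^+$ be the parts of valuation $\ge0$ and $>0$. The maximal bounded subgroup of $T_w(\cK)$ is $T^w\times\exp\ft_w^+$. The component group of $T_w(\cK)$ is $\Lambda_w=\Lambda/(1-w)\Lambda$. Since $H^1(\cK,T_w)=0$, regular semisimple elements of $\g(\cK)$ with the same image under $\chi$ are conjugate.

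An element of $\ft_w^+$ is \emph{shallow} \cite{Yun21} if it minimizes $\val\Delta$. Equivalently, every root has its least possible valuation, which is at most $1$. This is an open condition modulo $t\ft_w^+$.

The class $\KL(\bO)$ is the type of the centralizer of a general element of $\bO+t\g(\cO)$ \cite{KL88}. By Yun \cite{Yun21}, $\KL$ is injective and equals Lusztig's map $\Psi$. For exceptional groups we read it from the tables in \cite[\S2]{Lus12}. For classical groups it is given in terms of signed cycles by Spaltenstein's rule \cite{Spa88}, \cite[\S1]{Lus12}.

\begin{itemize}
\item In $\mathfrak{sp}$, an even part $2k$ gives a negative $k$-cycle. Two equal odd parts $k$ give a positive $k$-cycle.
\item In $\mathfrak{so}$, list the odd parts as $a_1\ge a_2\ge\cdots$. If $a_{2i-1}=a_{2i}$, they give a positive cycle of that length. Otherwise they give negative cycles of lengths $(a_{2i-1}-1)/2$ and $(a_{2i}+1)/2$. An unpaired last part $a>1$ gives a negative cycle of length $(a-1)/2$.
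\item In $\mathfrak{so}$, for an even part $b$, let $n(b)$ count the odd parts exceeding $b$. Two parts $b$ give a positive $b$-cycle if $n(b)$ is even, and two negative $b/2$-cycles if $n(b)$ is odd.
\end{itemize}
A partition is special in type D if all $n(b)$ are even, and in type B if all $n(b)$ are odd. It is special in type C if each odd part is exceeded by an even number of even parts.

\subsection{Lattices Attached to a Weyl Group Element}

Put $V_w=(1-w)\Lambda_\QQ$. A \emph{$w$-lattice} is a lattice $N$ with
\[
N^{\min}:=(1-w)\Lambda_{ad}\ \subset\ N\ \subset\ N^{\max}:=\Lambda_{sc}\cap V_w .
\]
It determines the subgroup $S(N)=\{\exp(2\pi i\nu)\mid\nu\in\ft,\ (1-w)\nu\in N\}$ of $T^w$, whose component group is $N/(1-w)\Lambda$.

If $w$ is elliptic in a Levi subgroup $L$, then $[N^{\max}:N^{\min}]$ is $\det(1-w|V_w)$ divided by the determinant of the Cartan matrix of $L$. We call $w$ \emph{primitive} if this index is $1$.

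There is a perfect pairing between $V_w$ and the corresponding space for $G^\vee$, given by
\[
\langle(1-w)\nu,n'\rangle_w=\langle\nu,n'\rangle .
\]
Its reduction modulo $\ZZ$ appears in \cite{KP85,Ree11}. Let $N^\sharp$ be the dual lattice of $N$. The operation $\sharp$ exchanges minimal and maximal lattices, so $N^\sharp$ is a $w$-lattice for $G^\vee$.

In simply laced types we identify roots with coroots. If then $N\subset N^\sharp$, we call $\df(N)=[N^\sharp:N]$ the \emph{defect} of $N$.

\section{Local Higgs Bundles}\label{sec:local}

Fix a nilpotent orbit $\bO$, and put $X=\bO+t\g(\cO)$. An element of $X$ is a \emph{generic lift} if it minimizes $\val\Delta$ on $X$. For $e+t\xi+\cdots$, this says that the lowest Taylor term of $\Delta$ at $e$ is nonzero on $\xi$. So it is an open condition modulo $t^2$.

\subsection{Generic Lifts}

\begin{lemma}\label{lem:family}
Let $\gamma$ be a generic lift, and identify its centralizer with some $T_w$.
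\begin{enumerate}
\item We have $w\in\KL(\bO)$ and $\ft_w^0\subset\g(\cO)$, and $\gamma$ is shallow.
\item Let $\xi_1,\dots,\xi_k$ span $t\g(\cO)$ modulo $t^{n+1}$. Put $R=\CC[[u_1,\dots,u_k]]$ and $\gamma_u=\gamma+\sum u_i\xi_i$. There is $g\in G(R((t)))$ with $g|_{u=0}=1$ such that $\Ad(g)\gamma_u$ is an $R$-point of $\ft_w^+$. The resulting map $\Spec R\to\ft_w^+/t^n\ft_w^+$ is dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
First take any $\xi_i\in t\g(\cO)$. Then $\Delta(\gamma_u)$ is a unit of $R((t))$. By Abhyankar's lemma, the $W$-torsor over $R((t))$ defined by $\chi(\gamma_u)$ is pulled back from $\cK$. So $\chi(\gamma_u)=\chi(\gamma_u')$ for an $R$-point $\gamma'_u$ of $\ft_w^+$ with $\gamma'_0=\gamma$.

The elements conjugating $\gamma_u$ to $\gamma'_u$ form a $T_w$-torsor. As $R((\tau))$ is factorial, its class lies in $H^1(\ZZ/r,\Lambda\otimes R((\tau))^\times)$. The group $R((\tau))^\times$ is the product of $\CC((\tau))^\times$ and a uniquely divisible group. So the class is determined at $u=0$, where it vanishes. This gives $g$.

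In particular, $\gamma$ has the same type as the generic point of any line through it in $\gamma+t\g(\cO)$. Hence all generic lifts have the same type, which is $\KL(\bO)$.

The derivative of $\gamma_u'$ in $u_i$ at $0$ is the orthogonal projection of $\xi_i$ to $\ft_w$. So the projection of $t\g(\cO)$ lies in $\ft_w^+$. For the pairing $\operatorname{Res}(\,\cdot\,,\cdot\,)\,dt/t$, this projection is the annihilator of $\ft_w\cap\g(\cO)\subset\ft_w^0$, while $\ft_w^+$ is the annihilator of $\ft_w^0$. Both inclusions are therefore equalities. This proves that $\ft_w^0\subset\g(\cO)$ and that the map in (2) has surjective differential. Finally, $\val\Delta$ is constant on $\Spec R$, so $\gamma$ is shallow.
\end{proof}

The lemma holds over any algebraically closed field containing $\CC$.

\subsection{Local Isomorphism}

We need to know that the Higgs bundles in a generic fiber are locally isomorphic. For classical groups, statements of this kind are found in \cite{Yun21,WWW24,WWW25}. We include a proof in the generality that we use. Fix $w\in\KL(\bO)$.

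\begin{proposition}\label{prop:conj}
Every shallow element of $\ft_w$ is $G(\cK)$-conjugate to a generic lift, and to no element of $(\overline\bO\setminus\bO)+t\g(\cO)$. Two generic lifts with the same image under $\chi$ are $K$-conjugate.
\end{proposition}

For the proof we may assume that $G$ is simple and simply connected. Let $\bI\subset K$ be the Iwahori subgroup, $\fn$ the nilradical of $\operatorname{Lie}B$, and $\mathfrak i^+=\fn+t\g(\cO)$. Put $\Gr=G(\cK)/K$ and $\Fl=G(\cK)/\bI$, and set
\[
\Fl_\gamma=\{g\bI\mid\Ad(g^{-1})\gamma\in\mathfrak i^+\},\qquad
\Gr_{\gamma,\bO}=\{gK\mid\Ad(g^{-1})\gamma\in X\}.
\]
The second assertion says that $T_w(\cK)$ is transitive on $\Gr_{\gamma,\bO}$. We adapt the use of the Steinberg variety in \cite{KL80}.

Let $Z=\{(\gamma,q)\mid\gamma\in X,\ q\in\Fl_\gamma\}$. Over a bounded part of $\Fl$ it is defined modulo a power of $t$, and we count dimensions relative to $X$.

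The $K$-orbits on $\Fl$ are indexed by the elements $y\in W_{\rm aff}$ that are shortest in $Wy$. The orbit of $y$ has dimension $\dim G/B+\ell(y)$. Its stabilizer $K_y$ is connected, and $\g(\cO)\cap\Ad(y)\mathfrak i^+=\fn\oplus\fu_y$ with $\fu_y\subset t\g(\cO)$ of codimension $\ell(y)$. So the part of $Z$ over this orbit has irreducible components
\[
Z_{y,V}=K\times^{K_y}(V+\fu_y),
\]
where $V$ runs over the components of $\bO\cap\fn$.

Since $\dim V=\frac12\dim\bO$, each $Z_{y,V}$ has relative dimension $b=\dim G/B-\frac12\dim\bO$. This is the dimension of the Springer fiber $\mathcal B_e$, $e\in\bO$. Thus $\dim\Fl_\gamma=b$ for very general $\gamma\in X$. The dimension of $\Fl_\gamma$ depends only on $w$ and $\val\Delta(\gamma)$ \cite{Bez96}, so it is $b$ for every shallow $\gamma$. It follows that $\Gr_{\gamma,\bO}$ is discrete, and that no reduction of $\gamma$ lies in $\overline\bO\setminus\bO$.

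Lusztig \cite{Lus96} defined an action of $W_{\rm aff}$ on $H_{2b}(\Fl_\gamma,\QQ)$, commuting with $\Lambda_w$. For $p\in\Gr_{\gamma,\bO}$, let $v_p$ be the sum of the components of the Springer fiber over $p$. Write $1$ for the base point of $\Gr$.

\begin{lemma}\label{lem:cyclic}
Let $Y\subset\Gr$ be a $K$-stable projective subvariety. There are $h_Y\in\QQ[W_{\rm aff}]$ and a $K$-stable proper closed subset $D_Y\subset X$, defined modulo a power of $t$, such that
\[
h_Yv_1=\sum_{p\in Y\cap\Gr_{\gamma,\bO}}v_p\qquad\text{for all }\gamma\in X\setminus D_Y .
\]
\end{lemma}

\begin{proof}
For a simple affine reflection $s$, let $\pi$ be the corresponding $\mathbb P^1$-fibration of $\Fl$. The $\alpha_s$-component of $\Ad(g^{-1})\gamma$ is a section $\sigma$ of a line bundle on $Z$. Its zero locus is a union of fibers of $\pi$. On homology we have
\begin{equation}\label{eq:hotta}
s=1+\pi^*\pi_*\sigma^!,
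\end{equation}
where $\sigma^!$ is the localized first Chern class; compare \cite{Hot84}. Indeed, the action of $s$ is pulled back from the Springer sheaf of semisimple rank one. There $\pi^*\pi_*\sigma^!$ factors through the summand supported at $0$, so it kills the other simple summand. On the summand at $0$ it is multiplication by the degree $-2$ of the line bundle.

Formula \eqref{eq:hotta} also defines an operator on the span of the cycles $[\overline Z_{y,V}]$, compatible with restriction to a general $\gamma$. We claim that these operators generate the whole span from the cycles with $y=1$.

Let $y\ne1$, and choose $s$ with $y'=ys<y$. Then $y'$ is shortest in $Wy'$. Also $\fu_y$ is the hyperplane $\sigma=0$ in $\fu_{y'}$. So $\sigma$ has a reduced irreducible zero divisor on $Z_{y',V}$. This divisor maps isomorphically to its image under $\pi$, and the lines through it sweep out a dense subset of $\overline Z_{y,V}$. The other zeros of $\sigma$ on $\overline Z_{y',V}$ lie over smaller orbits. Hence
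\[
s[\overline Z_{y',V}]=[\overline Z_{y,V}]+(\text{terms of length less than }\ell(y)),
\]
and the claim follows by induction.

The fibers of the $Z_{1,V}$ form a basis of $H_{2b}(\mathcal B_e)^{A(\bO)}$. This is the absolutely irreducible Springer representation $E_\bO$ of $W$, so it is generated by $v_1$. Thus the general fiber of any cycle in our span is $hv_1$, with $h$ independent of $\gamma$.

Now consider the pairs $(\gamma,q)$ with $\gamma$ a generic lift and $q$ over $Y\cap\Gr_{\gamma,\bO}$. Their fibers have pure dimension $b$. Apply the above to the sum of the components of this set that dominate $X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conj}]
\emph{Step 1: families.} Let $\Sk=\{gK\mid\ft_w^0\subset\Ad(g)\g(\cO)\}$ be Yun's skeleton \cite{Yun21}. It is closed in an affine Springer fiber, so it is a locally finite union of projective varieties \cite{KL88}. The group $T_w(\cK)$ acts on it through $\Lambda_w$. By Lemma~\ref{lem:family}, it contains $\Gr_{\gamma,\bO}$ for every shallow $\gamma$.

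Let $\fv_n\subset\ft_w^+/t^n\ft_w^+$ be the open set of shallow classes. For $gK\in\Sk$, the element $\Ad(g^{-1})\gamma$ modulo $t^n$ depends only on the class of $\gamma$. So
\[
\cF_n=\{(\gamma,p)\in\fv_n\times\Sk\mid p\in\Gr_{\gamma,\bO}\}
\]
is well defined. It is nonempty, and it is closed because we may replace $\bO$ by $\overline\bO$. Its irreducible components are therefore finite over $\fv_n$.

Let $D\subset X$ be a $K$-stable proper closed subset defined modulo $t^n$. Lemma~\ref{lem:family}(2) gives an $R$-point of $\cF_n$ through any given point. This $R$-point dominates $\fv_n$, and at its generic point $\Ad(g^{-1})\gamma\notin D$. So every component of $\cF_n$ surjects onto $\fv_n$, which proves the first assertion. It also follows that for a very general shallow $\gamma$, we have $\Ad(g^{-1})\gamma\notin D_Y$ for all $gK\in\Gr_{\gamma,\bO}$ and all $Y$.

\emph{Step 2: very general $\gamma$.} Let $\overline H$ be the space of $\Lambda_w$-coinvariants of $H_{2b}(\Fl_\gamma,\QQ)$. It is finite dimensional \cite{KL88}. The Local Main Theorem of \cite{Yun14} says that $\QQ[\Lambda]^W$ acts on $H_c^*(\Fl_\gamma)$ through the natural map to $\QQ[\Lambda_w]$. The top homology embeds in the dual of $H_c^{2b}$. So $\QQ[\Lambda]^W$ acts on $\overline H$ by the augmentation. Thus $\Lambda$ acts unipotently on $\overline H$, and trivially on each composition factor.

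Choose a primitive idempotent $\epsilon\in\QQ[W]$ that fixes $v_1\in E_\bO$. It fixes every $v_p$. Since $\epsilon\QQ[W]\epsilon=\QQ\epsilon$, each operator $\epsilon h\epsilon$ with $h\in\QQ[W_{\rm aff}]$ has only one eigenvalue on $\epsilon\overline H$.

Let $g_1K,\dots,g_kK$ represent the $\Lambda_w$-orbits on $\Gr_{\gamma,\bO}$. The corresponding vectors in $\epsilon\overline H$ are linearly independent. Choose $Y$ containing all $g_i^{-1}g_jK$, and apply Lemma~\ref{lem:cyclic} to each $\Ad(g_i^{-1})\gamma$. It shows that $\epsilon h_Y\epsilon$ acts on the span of these vectors by a matrix with positive entries. Such a matrix has a simple eigenvalue, by the Perron--Frobenius theorem. Hence $k=1$.

\emph{Step 3: all shallow $\gamma$.} A finite dominant map from an irreducible variety to a normal one is universally open. So every component of $\cF_1\times_{\fv_1}\cF_1$ dominates $\fv_1$. By Step 2 and the countability of $\Lambda_w$, each component lies in the graph of an element of $\Lambda_w$. So every fiber of $\cF_1$ is one orbit.
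\end{proof}

\subsection{Local Automorphisms}

\begin{theorem}\label{thm:aut}
The set $N_\bO$ of \eqref{eq:N} is a $w$-lattice, stable under the centralizer $Z_W(w)$. The centralizer in $K$ of any generic lift is $S(N_\bO)\times\exp\ft_w^+$. Moreover, $\nu\in\Lambda_\QQ$ admits an orbit $\bO'$ as in \eqref{eq:N} if and only if $(1-w)\nu\in N_\bO$, and in that case $N_{\bO'}=N_\bO$.
\end{theorem}

\begin{proof}
Let $\gamma$ be a generic lift. Its centralizer in $K$ is bounded. By Lemma~\ref{lem:family} it is $S\times\exp\ft_w^+$, with $Z(G)(T^w)^\circ\subset S\subset T^w$. By Proposition~\ref{prop:conj} and commutativity, it is the stabilizer of every point of $\Gr_{\gamma,\bO}$. Put $s=\exp(2\pi i\nu)$ and $H=G_\nu$. We claim that $s\in S$ if and only if $\nu$ admits an orbit $\bO'$.

Suppose $s\in S$. Let $g\in G(\CC((\tau)))$ be the element that conjugates $T$ to the centralizer of $\gamma$. Then $gsg^{-1}\in K$ has finite order, so after conjugating by $K$ it equals $s$. After a further constant conjugation, $g\in H(\CC((\tau)))$. Then $w$ lies in the Weyl group of $H$, and $\gamma\in\mathfrak h(\cO)$ has type $w$ in $H$.

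Let $\bO'\subset\bO$ be the $H$-orbit of $\gamma(0)$. The discriminant of $H$ divides $\Delta|_{\mathfrak h}$, and $\gamma$ minimizes $\val\Delta$ on the irreducible set $\bO'+t\mathfrak h(\cO)$. So $\gamma$ minimizes the valuation of each factor. It is thus a generic lift of $\bO'$, and $w\in\KL_H(\bO')$.

Conversely, suppose $\bO'$ is given. Embed $T_w$ in $H_\cK$. An element that is shallow for $G$ is shallow for $H$. Proposition~\ref{prop:conj} for $H$ gives a point of $\Gr^H_{\gamma,\bO'}\subset\Gr_{\gamma,\bO}$, and the central element $s$ of $H$ fixes it. This proves the claim. It also shows that $\bO'$ and $\bO$ have the same group $S$.

The claim says that $N_\bO=\{(1-w)\nu\mid\exp(2\pi i\nu)\in S\}$. So $N_\bO$ is a group containing $N^{\min}$. The roots of $G_\nu$ are integral on $\nu$, so $(1-w)\nu$ lies in the coroot lattice whenever $w$ is in the Weyl group of $G_\nu$. Thus $N_\bO\subset N^{\max}$. Stability under $Z_W(w)$ is clear from \eqref{eq:N}.
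\end{proof}

Evaluation at $t=0$ now gives the homomorphism
\[
\rho:N_\bO\longrightarrow N_\bO/N^{\min}\longrightarrow A(\bO).
\]
By the proof, $\rho((1-w)\nu)$ is conjugate to the class of $\exp(2\pi i\nu)$ in the centralizer of an element of $\bO'$. So its conjugacy class does not depend on the generic lift.

\begin{corollary}\label{cor:local}
\begin{enumerate}
\item If $w$ is elliptic in a Levi subgroup $L$, then $N_\bO=N_{\bO'}$ for the $L$-orbit $\bO'$ with $w\in\KL_L(\bO')$.
\item If $G$ is simply laced, then $N_\bO\subset N_\bO^\sharp$.
\item Suppose that $\bO'$ in \eqref{eq:N} is distinguished and that $G_\nu$ is not a Levi subgroup. Then $\rho((1-w)\nu)\ne1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take a general $w$-invariant $\nu$. For (2), let $(1-w)\nu\in N_\bO$. Then $N_\bO=N_{\bO'}$ lies in the root lattice of $G_\nu$, on which $\nu$ is integral.

Part (3) is an argument from \cite{Som98}. Take $G$ adjoint and $e\in\bO'$. If $s=\exp(2\pi i\nu)$ lies in $G_e^\circ$, then it lies in a torus $C\subset G_e$. We have $C\subset G_\nu$, and $C$ is central there because $e$ is distinguished. So $G_\nu=Z_G(C)$ is a Levi subgroup.
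\end{proof}

\begin{remark}\label{rem:jordan}
Let $\bO=G\cdot(z+\bO_L)$ be any adjoint orbit, with $z$ semisimple, $L=Z_G(z)$ and $\bO_L$ nilpotent. Every element of $\bO+t\g(\cO)$ is $K$-conjugate into $z+\bO_L+t\mathfrak l(\cO)$, and $\ft/W_L\to\ft/W$ is \'etale at $z$. So Proposition~\ref{prop:conj}, applied in $L$, and the description of the centralizer extend to $\bO$. We take $w\in\KL_L(\bO_L)$ and $N_\bO:=N_{\bO_L}$.

If $\val\Delta=1$, then $L$ has semisimple rank one and $\bO_L$ is regular. In this case $w=s_\alpha$, $N_\bO=\ZZ\alpha^\vee$ and $S(N_\bO)=\ker\alpha$.
\end{remark}

\section{Residually Nilpotent Hitchin Systems}\label{sec:global}

From now on $G$ is simple. For later use, $\bO$ may be any nonzero adjoint orbit in this section.

\subsection{The Hitchin Base}

\begin{definition}
Let $\bH_\bO^{\KL}$ be the set of $a\in\bH$ such that $\Delta(a)$ has only simple zeros away from $x$, and the germ of $a$ at $x$ is $\chi(\gamma)$ for a generic lift $\gamma$ of $\bO$.
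\end{definition}

For such $a$, let $\tS\to\Sigma$ be the normalized cameral curve, a Galois cover with group $W$. On a component of degree $k$, each root has $k(2g-1)$ zeros, and at most $k$ of them lie over $x$. So each reflection has a fixed point away from $x$ on each component. In particular, $\tS$ is connected.

It follows that a Higgs bundle over $a$ has no invariant reduction to a proper parabolic subgroup. Its automorphisms lie in $T^W$, and all roots are trivial on them by Remark~\ref{rem:jordan}. So it lies in $\bM^s$. If its residue is in $\overline\bO$, then it is in $\bO$, by Proposition~\ref{prop:conj}.

There is such a Higgs bundle of every topological type: glue a Kostant section over $\Sigma\setminus x$ to a generic lift, and modify by a cocharacter at an unramified point.

Consider the following open condition on $(E,\theta)$:
\begin{equation}\tag{$*$}
\text{for every $y\in\Sigma$, no nonzero section of $\ad E\,(2y)$ commutes with $\theta$.}
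\end{equation}

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item The variety $\bM^s_{\tO}$ is smooth and irreducible.
\item If some point of $\bM^s_\bO$ satisfies $(*)$, then a general point lies over $\bH_\bO^{\KL}$.
\item If $\bO\ne0$ is nilpotent, then some point of $\bM^s_\bO$ satisfies $(*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be an effective divisor, and restrict Higgs bundles to the finite scheme $x+D$. The obstruction space for this map of stacks is $\mathbb H^2$ of the complex $\ad E(-x-D)\to\ad E\otimes\omega(-D)$. By Serre duality, restriction is smooth wherever no nonzero section of $\ad E(D)$ commutes with $\theta$.

(1) Taking $D=0$, the residue map is smooth on $\bM^s$. So $\bM^s_{\tO}$ is smooth of dimension $2(g-1)\dim G+\dim\bO$. For $n>0$, the bundles with $h^0(\ad E)=n$ have codimension greater than $n$ \cite[Proposition 2.1.2]{BD}. Each carries a family of Higgs fields of dimension at most $\dim\bO+(g-1)\dim G+n$. So they contribute no component. Over the bundles with $h^0(\ad E)=0$, our space is open in an affine bundle over a bundle with fiber $\tO$.

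(2) The case $D=x$ shows that a general Higgs field is a generic lift at $x$. Since $\Delta$ is reduced on $\g$, the case $D=2y$ shows that a double zero of $\Delta$ at a given $y\ne x$ occurs in codimension two. Now let $y$ vary.

(3) Take a holomorphic Higgs bundle $(E_0,\theta_0)$ of our topological type whose $\omega$-valued cameral curve is smooth \cite{Fal93}. It lies in $\bM^s$. It is in the closure of $\bM^s_\bO$, since $0\in\overline\bO$ and the residue map is smooth. The field $\theta_0$ is everywhere regular. By Kostant's theorem, $\mathfrak z:=\ker\ad\theta_0\cong\bigoplus\omega^{-m_i}$, where $1=m_1<m_2\le\cdots$ are the exponents. Counting degrees gives
\[
H^0(\mathfrak z(y))=0,\qquad H^0(\wedge^2\mathfrak z\otimes\omega(x+2y))=0\qquad\text{for all }y .
\]
Both groups are $\mathbb H^0$ of two-term complexes of vector bundles built from $\ad\theta_0$. By semicontinuity and the compactness of $\Sigma$, they also vanish for $\mathfrak z=\ker\ad\theta$, with $(E,\theta)$ general in $\bM^s_\bO$.

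The first vanishing makes restriction to $x+y$ smooth. Hence a general $\theta$ is nowhere zero as a section of $\ad E\otimes\omega(x)$. If $\sigma\in H^0(\ad E(2y))$ commutes with $\theta$, the second vanishing gives $\theta\wedge\sigma=0$. So $\sigma$ is a section of $\omega^{-1}(2y-x)$, which has negative degree.
\end{proof}

For nilpotent $\bO$, the set $\bH_\bO^{\KL}$ is therefore dense in $\bH_\bO$. By Proposition~\ref{prop:conj} it depends only on $\KL(\bO)$. Conversely, it determines this class as the monodromy of $\tS$ at $x$. Hence
\begin{equation}\label{eq:base}
\bH_\bO=\bH_{\bO^\vee}\iff\KL(\bO)=\KL(\bO^\vee).
\end{equation}

\subsection{Generic Fibers}

Fix $a\in\bH_\bO^{\KL}$, and a point of $\tS$ over $x$ with monodromy $w$. Let $j:U\hookrightarrow\Sigma$ be the complement of $x$ and of the zeros of $\Delta(a)$. Let $\uL$ be the local system on $U$ defined by $\tS$. At each puncture $y$, with monodromy $w_y$, we have the restriction map $\res_y$ to $H^1(S^1,\uL)=\Lambda_{w_y}$. These maps fit into an exact sequence
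\begin{equation}\label{eq:res}
H^1_c(U,\uL)\to H^1(U,\uL)\xrightarrow{\ \res\ }\bigoplus_y\Lambda_{w_y}\to\Lambda_W\to0,
\end{equation}
where $\Lambda_W=H^2_c(U,\uL)$ is the group of coinvariants.

\begin{definition}\label{def:prym}
Let $N$ be a $w$-lattice. Put $N_x=N$, and put $N_y=\ZZ\alpha^\vee$ if $y\ne x$ and $w_y=s_\alpha$. Let $H_N\subset H^1(U,\uL)$ consist of the classes $c$ with $\res_yc\in N_y/(1-w_y)\Lambda$ for all $y$. Its image $\Pi(N)$ in rational cohomology is a lattice in the polarizable Hodge structure $H^1(\tS,\Lambda_\QQ)^W$. We set
\[
\Prym_a(N)=H^1(\tS,\ft\otimes\cO_{\tS})^W/\Pi(N).
\]
\end{definition}

We describe the fibers by torsors, as in \cite{Fal93,DG02}. Let $J_N$ be the sheaf on $\Sigma$ of $W$-equivariant holomorphic maps $\tS\to T$ whose value over each puncture $y$ lies in $S(N_y)$. Let $\mathfrak j$ be the sheaf of equivariant holomorphic maps to $\ft$.

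\begin{lemma}\label{lem:torsors}
There is an exact sequence $0\to\Prym_a(N)\to H^1(\Sigma,J_N)\to\pi_1(G)\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the complex $\exp:\mathfrak j\to J_N$, in degrees $0$ and $1$. On $U$ it resolves $\uL$. The map $\mathcal C\to Rj_*\uL$ is an isomorphism on $\mathcal H^0$. On $\mathcal H^1$ at $y$, it is the inclusion of $\pi_0S(N_y)=N_y/(1-w_y)\Lambda$ in $\Lambda_{w_y}$. Since $H^2(U,\uL)=0$, we get an exact sequence
\[
0\to\mathbb H^1(\mathcal C)\to H^1(U,\uL)\to\bigoplus_y\Lambda/N_y\to\mathbb H^2(\mathcal C)\to0 .
\]
So $\mathbb H^1(\mathcal C)=H_N$. All reflections occur as local monodromies, and $N\subset\Lambda_{sc}$. Hence \eqref{eq:res} gives $\mathbb H^2(\mathcal C)=\Lambda/\Lambda_{sc}$. The lemma now follows from the exact sequence
\[
\mathbb H^1(\mathcal C)\to H^1(\mathfrak j)\to H^1(J_N)\to\mathbb H^2(\mathcal C)\to0 .\qedhere
\]
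\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:generic}, we may assume that $a\in\bH_\bO^{\KL}$ and that the fiber is smooth. Any two Higgs bundles over $a$ with residue in $\bO$ are formally isomorphic at every point, by Proposition~\ref{prop:conj} and Remark~\ref{rem:jordan}. By Artin approximation, they are locally isomorphic in the analytic topology.

By Theorem~\ref{thm:aut}, the local isomorphism classes of triples $(E,\theta,\te)$ correspond to the $N_\bO$-orbits of $\te$. The automorphism sheaf of such a triple is $J_N$ with $N=N_{\te}$. So the triples locally isomorphic to it, of all topological types, are classified by $H^1(\Sigma,J_N)$.

Modifications at an unramified point produce every topological type. By Lemma~\ref{lem:torsors}, each type is therefore taken on exactly one component of $H^1(\Sigma,J_N)$. Twisting thus gives a holomorphic bijection onto the fiber from the disjoint union of the $\Prym_a(N_{\te})$, one for each orbit. It is an isomorphism because the fiber is smooth.
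\end{proof}

The same proof describes any smooth fiber over $\bH_\bO^{\KL}$ when $\bO$ is not nilpotent.

\subsection{The Dual Abelian Variety}

We pair the rational cohomology groups for $G$ and $G^\vee$ by the cup product on $U$, which is $1/|W|$ times the cup product on $\tS$. The next proposition extends a computation of Donagi and Pantev \cite{DP12}.

\begin{proposition}\label{prop:dual}
\begin{enumerate}
\item The lattice $\Pi(N)$ determines $N$. If $N\subset N'$, then $\Pi(N')/\Pi(N)\cong N'/N$.
\item The dual lattice of $\Pi(N)$ is $\Pi(N^\sharp)$. So $\Prym_a(N)$ for $G$ and $\Prym_a(N')$ for $G^\vee$ are dual if and only if $N'=N^\sharp$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The $N_y$ with $y\ne x$ generate the image of $\Lambda_{sc}$ in $\Lambda_W$. So by \eqref{eq:res}, the map $\res_x:H_{N^{\max}}\to N^{\max}/N^{\min}$ is onto. A torsion class is given by a cocycle $v\mapsto(1-v)\nu$ on $W$, with $\exp(2\pi i\nu)\in T^W$. The conditions at $y\ne x$ force $\nu\in\Lambda_{ad}$, so the map kills torsion. It therefore descends to $\Pi(N^{\max})$, and $\Pi(N)$ is the preimage of $N/N^{\min}$.

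(2) Let $c$ and $c'$ be integral classes for $G$ and $G^\vee$ with torsion residues. On the circle around $y$, a cocycle for $c$ is the coboundary of a rational cochain, with value $\nu_y$ such that $(1-w_y)\nu_y$ represents $\pm\res_yc$. Subtracting these coboundaries gives a cocycle with compact support. Pairing it with $c'$, we find
\[
c\cup c'\equiv\pm\sum_y\langle\res_yc,\res_yc'\rangle_{w_y}\pmod\ZZ .
\]
Since $(\ZZ\alpha^\vee)^\sharp=\ZZ\alpha$, the lattices $\Pi(N)$ and $\Pi(N^\sharp)$ pair integrally.

Conversely, take an element of the dual of $\Pi(N)$. It pairs integrally with $H^1_c(U,\uL)$. By Poincar\'e duality it comes from an integral class $c'$, whose residues are torsion. These residues define a character of $\bigoplus N_y/(1-w_y)\Lambda$. By the congruence and \eqref{eq:res}, this character vanishes on the kernel of the map to $\Lambda_W$. So it is the restriction of a character $\exp(2\pi i\nu')$ of $\Lambda_W$.

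The torsion class $v\mapsto(1-v)\nu'$ defines the inverse character. Adding it to $c'$, we get $c'\in H_{N^\sharp}$.
\end{proof}

\section{Parabolic Hitchin Systems: Induced Orbits}\label{sec:par}

In this section $G$ is simply laced. The lattices $N_{\te}$ do not depend on the isogeny type, so we take $G$ simply connected. Their defects are defined, by Corollary~\ref{cor:local}(2). We first express the defect as a characteristic number.

The universal adjoint bundle exists on $\Sigma\times\bM^s$. Let $\eta\in H^2(\bM^s,\QQ)$ be the integral over $\Sigma$ of its second Chern character.

\begin{lemma}\label{lem:degree}
Let $F$ be a component of a smooth fiber over $\bH_\bO^{\KL}$, a torsor over $\Prym_a(N)$. Then $\eta|_F$ is the cup product form on $\Pi(N)=H_1(F,\ZZ)$, times a nonzero constant depending only on $G$. The discriminant of the cup product form is $|Z(G)|^{2g}\df(N)$.
\end{lemma}

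\begin{proof}
The first assertion is the Chern--Weil computation of \cite{AB83}. Let $\xi,\xi'$ be closed $\uL_{\mathbb R}$-valued $1$-forms with compact support in $U$, representing integral compactly supported classes. Such classes span $\Pi(N)_\QQ$. View the forms as taking values in the centralizer of $\theta$.

Choose a connection $\nabla$ on $E$ that induces its holomorphic structure and preserves this centralizer on the supports of $\xi$ and $\xi'$. The connections $\nabla+2\pi i(r\xi+r'\xi')$, for $(r,r')\in\mathbb R^2/\ZZ^2$, define the real $2$-torus in $F$ spanned by the two classes. The curvature of this family is $F_\nabla+2\pi i(dr\wedge\xi+dr'\wedge\xi')$. So $\eta$ has integral $\pm\int_\Sigma\kappa(\xi\wedge\xi')$ on the torus, where $\kappa$ is the Killing form and the sign is universal.

For the second assertion, let a subscript $ad$ refer to the adjoint group $G^\vee$. By Proposition~\ref{prop:dual}, the discriminant is
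\[
[\Pi_{ad}(N^\sharp):\Pi(N)]=\df(N)\,[\Pi_{ad}(N):\Pi(N)].
\]
The sequence $1\to Z(G)\to J_N\to J_{N,ad}\to1$ is exact. The group $H^0(J_{N,ad})$ is trivial, and $H^1(J_N)=\Prym_a(N)$ by Lemma~\ref{lem:torsors}. So the last index is the order of $H^1(\Sigma,Z(G))$.
\end{proof}

Let $P\ne G$ be a parabolic subgroup with Levi factor $L$ and nilradical $\fu$, and let $\bO_L$ be a nilpotent $L$-orbit. Let $\bO$ be the induced orbit. Its preimage $\tO$ in $G\times^P(\overline\bO_L+\fu)$ is a cover of $\bO$, contained in $G\times^P(\bO_L+\fu)$.

\begin{theorem}\label{thm:ind}
For every $\te\in\tO$ we have $\df(N_{\te})=\df(N_{\bO_L})$.
\end{theorem}

\begin{proof}
We use the mass deformation of \cite{CDT13}. Choose a semisimple $z$ with centralizer $L$, and consider the family
\[
\mathcal Y_m=G\times^P(mz+\overline\bO_L+\fu),\qquad m\in\CC .
\]
Its total space is proper over $\CC\times\g$. For $m\ne0$, the fiber is the closure of the orbit $\bO_m=G\cdot(mz+\bO_L)$.

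Consider points of $\bM^s$ together with $m$ and a lift of the residue to $\mathcal Y_m$. Restrict to the open subset of $\CC\times\bH$ over which all Higgs bundles lie in $\bM^s$ and all lifts lie in $G\times^P(mz+\bO_L+\fu)$. This open set contains $\{0\}\times\bH_\bO^{\KL}$. We obtain a variety $\cX$ that is proper over it. It is smooth over $\CC$, because the residue map is smooth.

Let $\cX\to\mathcal A$ be the Stein factorization. As $\mathcal A$ is normal, it is smooth at a general point of the divisor $\mathcal A_0$. The function $m$ vanishes to order one there, since $\cX_0$ is reduced. The map $\cX_0\to\mathcal A_0$ is smooth over a general point. So $\cX\to\mathcal A$ is a proper submersion over a neighborhood of such a point.

Thus any component $F$ of a general fiber for $\tO$ is isotopic in $\cX$ to the nearby fibers $F'$. By Lemma~\ref{lem:generic}(3), $F$ contains a point satisfying the open condition $(*)$. By Lemma~\ref{lem:generic}(2), we can then choose $F'$ over $\{m\}\times\bH^{\KL}_{\bO_m}$ with $m\ne0$. By Remark~\ref{rem:jordan}, $F'$ is a torsor over some $\Prym_{a'}(N_{\bO_L})$. The class $\eta$ has the same discriminant on $F$ and on $F'$. Now apply Lemma~\ref{lem:degree}.
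\end{proof}

\begin{corollary}\label{cor:ind}
If $\df(N_{\bO_L})=1$, then $N_{\te}=N_\bO=N_\bO^\sharp$ for every $\te\in\tO$.
\end{corollary}

\begin{proof}
We have $N_{\te}\subset N_\bO\subset N_\bO^\sharp\subset N_{\te}^\sharp$, and the two ends agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(1)]
Take $\bO_L=0$. Its class is $w=1$, so its defect is $1$. By Corollary~\ref{cor:ind}, $N_\bO$ is self-dual and fixes each of the $\deg\mu_P$ points of $\mu_P^{-1}(e)$. Apply Theorem~\ref{thm:A} and Proposition~\ref{prop:dual}.
\end{proof}

\section{Special Orbits}\label{sec:special}

\subsection{Simply Laced Types}

\begin{proposition}\label{prop:ADE}
Let $G$ be simply laced. Then $N_\bO=N_\bO^\sharp$ if and only if $\bO$ is special. In that case, $\rho(N_\bO)$ is the kernel of $A(\bO)\to\bar A(\bO)$.
\end{proposition}

If $w$ is primitive, there is only one $w$-lattice. It is then self-dual, and $\rho$ is trivial. This settles type A.

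\begin{proof}[Proof in type D]
Take $\Lambda=\ZZ^n$, and let $I$ be the set of negative cycles of $w$. For $J\subset I$, let $\nu_J$ have entries $\frac12$ on the cycles in $J$ and $0$ elsewhere. The vectors $(1-w)\nu_J$ identify the torsion of $\Lambda_w$ with $\mathbb F_2^I$, and the pairing becomes $\frac12|J\cap J'|$ modulo $\ZZ$. So $N_\bO$ corresponds to a subspace $C\subset C^\perp\subset\mathbb F_2^I$.

The group $G_{\nu_J}$ is a product of two special orthogonal groups. By Theorem~\ref{thm:aut}, $J\in C$ if and only if the partition of $\bO$ is a union $\lambda'\cup\lambda''$, where $\KL(\lambda')$ consists of the cycles in $J$ and $\KL(\lambda'')$ of all the others.

Suppose that $\bO$ is special. By Section~\ref{ss:KL}, the set $I$ is a disjoint union of pairs, one for each $i$ with $a_{2i-1}>a_{2i}$. Taking $\lambda'=[a_{2i-1},a_{2i}]$ shows that each pair lies in $C$. So the pairs span $C$, and $C=C^\perp$. Their images under $\rho$ act by $-1$ on the two Jordan blocks $a_{2i-1},a_{2i}$ and trivially on the others. These elements generate the kernel of $A(\bO)\to\bar A(\bO)$, by the description of $\bar A(\bO)$ in \cite[\S5]{Som01}.

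Suppose that $\bO$ is not special, and that $C=C^\perp$. Some even part $b$ has $n(b)$ odd, and it gives a pair $J$ of negative $b/2$-cycles. An element of $Z_W(w)$ exchanges these two cycles, so $C$ is stable under their transposition. If some element of $C$ meets $J$ in one point, it follows that $J\in C$. Otherwise $J\in C^\perp=C$.

In both cases the partition is $[b+1,b-1]\cup\lambda''$ as above. Now $b$ is a part of $\lambda''$ exceeded by an even number of odd parts. So $\KL(\lambda'')$ has a positive $b$-cycle. But $w$ has none, a contradiction.
\end{proof}

\begin{proof}[Proof in type E]
We argue by induction on the rank. Defects are multiplicative over simple factors.

\emph{Special orbits.} The orbits listed in (N1) have primitive classes. Indeed, each class has the same name as its orbit, except that the last one has characteristic polynomial $\Phi_6^4$. (Here $\Phi_k$ is the cyclotomic polynomial.) Every other special orbit is induced from a special orbit, so Corollary~\ref{cor:ind} applies.

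\emph{Non-special orbits.} Let $\bO$ be non-special. If it is not rigid, then by (N2) it is birationally induced from some $\bO_L$, which is non-special by (N1). Theorem~\ref{thm:ind} gives $\df(N_\bO)=\df(N_{\bO_L})>1$.

So let $\bO$ be rigid. When $w$ is not elliptic, Corollary~\ref{cor:local}(1) reduces to a non-special orbit $\bO'$ of a Levi subgroup $L$, as follows. We omit the primes on the names in $E_7$.
\[
\begin{array}{c|ccccc}
\bO&3A_1&A_2+3A_1&A_3+A_1&A_3+2A_1&2A_2+A_1\\\hline
L&D_4&D_4+A_2&D_5&D_7&E_6\\
\bO'&[3,2^2,1]&[3,2^2,1]\times[3]&[5,2^2,1]&[5,2^4,1]&2A_2+A_1
\end{array}
\]
Nine rigid non-special orbits remain. In the next table, the last column gives the Dynkin indices of $\bO$ and $\bO'$.
{\small\[
\begin{array}{c|c|c|c|c|c}
G&\bO&w&G_\nu&\bO'&\text{indices}\\\hline
E_7&4A_1&7A_1&D_6+A_1&[3,2^4,1]\times[2]&4,\ 5\\
E_8&4A_1&8A_1&E_7+A_1&4A_1\times[2]&4,\ 5\\
E_8&A_3+A_2+A_1&2A_3+2A_1&E_7+A_1&(A_3+A_2+A_1)\times[2]&15,\ 16\\
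E_8&A_5+A_1&A_5+A_2+A_1&E_7+A_1&(A_5+A_1)\times[2]&36,\ 37\\\hline
E_6&2A_2+A_1&\Phi_3^3&3A_2&\text{regular}&9,\ 12\\
E_8&2A_2+2A_1&\Phi_3^4&E_6+A_2&(2A_2+A_1)\times[3]&10,\ 13\\
E_8&2A_3&\Phi_4^4&D_8&[5,4^2,3]&20,\ 22\\
E_8&A_4+A_3&\Phi_5^2&2A_4&\text{regular}&30,\ 40\\
E_8&D_5(a_1)+A_2&\Phi_2^2\Phi_4^2\Phi_6&D_8&[7,4^2,1]&34,\ 38
\end{array}
\]}%
Assume that $N_\bO=N_\bO^\sharp$. We will find $\nu$ with $(1-w)\nu\in N_\bO$ and $G_\nu$ as shown. The orbit of $G_\nu$ with class $w$ is the listed $\bO'$. Theorem~\ref{thm:aut} then gives $\bO'\subset\bO$, which the indices rule out.

In the first four rows there is a root $\alpha$ with $w\alpha=-\alpha$. Then $2\alpha\in N_\bO$, and $s_\alpha$ preserves $N_\bO$. If $(n,\alpha)$ is odd for some $n\in N_\bO$, then $n-s_\alpha n$ is an odd multiple of $\alpha$, so $\alpha\in N_\bO$. Otherwise $\alpha\in N_\bO^\sharp=N_\bO$. So we can take $\nu=\alpha/2$.

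In the last five rows $w$ is not primitive, so $N_\bO\ne N^{\min}$. Choose $(1-w)\nu\in N_\bO$ with $\nu$ of prime order $p$ modulo $\Lambda_{ad}$. Since $p$ divides $\det(1-w)$, we have $p=3,3,2,5,2$ respectively. The group $G_\nu$ is semisimple, and $w$ is elliptic in it. Apart from the listed groups, the only candidates are $A_8$ for $p=3$ and $E_7+A_1$ for $p=2$. Their Weyl groups have no elements with the given characteristic polynomials.

\emph{The canonical quotient.} By the tables of \cite{Lus12}, the special orbits with non-primitive class are $A_3+A_2+A_1$ in $E_7$, which has $A(\bO)=1$, and those below. The first two occur in both $E_7$ and $E_8$, and the others in $E_8$.
\[
\begin{array}{c|c|c|c}
\bO&G_\nu&\bO'&w\text{ on }V_w\\\hline
A_3+A_2&D_4+2A_1&D_4(a_1)+2A_1&\Phi_2^2\Phi_4^2\\
E_7(a_4)&D_6+A_1&D_6(a_1)+A_1&\Phi_2\Phi_4\Phi_8\\
D_4+A_2&D_5+2A_1&D_5(a_1)+2A_1&\Phi_2^3\Phi_4\Phi_6\\
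D_5+A_2&E_7+A_1&E_7(a_4)+A_1&\Phi_2^2\Phi_4\Phi_8\\
D_7(a_1)&E_7+A_1&E_7(a_3)+A_1&\Phi_2^2\Phi_6\Phi_{10}\\
E_8(b_4)&E_7+A_1&E_7(a_1)+A_1&\Phi_2^2\Phi_{14}\\
E_8(b_6)&E_6+A_2&E_6(a_1)+A_2&\Phi_3\Phi_9
\end{array}
\]
These are also exactly the special orbits with $A(\bO)\ne\bar A(\bO)$ \cite[\S13.1]{Lus84}, \cite{Som01}. The quotient map is $S_2\to1$ in the first six rows and $S_3\to S_2$ in the last.

In each row, $\bO'\subset\bO$ is a distinguished orbit of a non-Levi subgroup $G_\nu$ \cite{Som98}. Its Kazhdan--Lusztig class lies in that of $\bO$, and the last column records the common characteristic polynomial. So $\rho$ is nontrivial, by Corollary~\ref{cor:local}(3). In the last row $[N^{\max}:N^{\min}]=9$, so the image is $\ZZ/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}, and of Theorem~\ref{thm:B} in simply laced types]
By \eqref{eq:base} and the injectivity of $\KL$, the only possible $\bO^\vee$ is $\bO$. For points $\te,\te'$ of any two covers we have
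\[
N_{\te'}\subset N_\bO\subset N_\bO^\sharp\subset N_{\te}^\sharp .
\]
By Proposition~\ref{prop:dual}, the two components are dual exactly when all these lattices agree. That is, $N_\bO$ must be self-dual, and $\rho(N_\bO)$ must fix $\te$ and $\te'$. Now apply Proposition~\ref{prop:ADE} and Theorem~\ref{thm:A}.
\end{proof}

\subsection{The Remaining Types}

By Proposition~\ref{prop:dual} and \eqref{eq:base}, condition (2) of Theorem~\ref{thm:B} implies
\begin{equation}\label{eq:nec}
\KL(\bO)=\KL(\bO^\vee)\qquad\text{and}\qquad N_\bO^\sharp\subset N_{\bO^\vee}.
\end{equation}
Conversely, suppose that the classes agree, that $\ker\rho=N^{\min}$ for $\bO$, and that $N_{\bO^\vee}$ is maximal. Then the Galois cover of $\bO$ with group $A(\bO)$ has minimal lattices. So its fibers are dual to those of $\bO^\vee$.

\begin{proof}[Proof of Theorem~\ref{thm:B} in types B and C]
The matching of classes is known \cite{WWW24,Lus12}, and follows quickly from Section~\ref{ss:KL}. A class comes from type C exactly when it has no positive cycle of even length. An orbit of type B has such a class exactly when it is special, and the matching partition of type C is then special. Both types have the same number of special orbits. So the orbits that have a partner with the same class are exactly the special ones.

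For an orbit of type C, the partition and its class split compatibly along any set of negative cycles. So its lattice is maximal.

For an orbit of type B, a nonzero element of $N_\bO/N^{\min}$ is given by a nonempty set $J$ of negative cycles. As in type D, it splits the partition as $\lambda'\cup\lambda''$, and acts by $-1$ on the blocks of $\lambda'$. Since $\KL(\lambda')$ has no positive cycle, the largest part of $\lambda'$ is odd and occurs once in $\lambda'$. So our element has determinant $-1$ in the corresponding orthogonal factor of the reductive centralizer. Hence $\ker\rho=N^{\min}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B} in types $G_2$ and $F_4$]
Here $G^\vee\cong G$, and the identification of Weyl groups exchanges long and short reflections. We use the tables of \cite{Lus12}.

The non-special orbits $A_1$ of $G_2$ and $A_1$, $A_2+\tilde A_1$, $B_2$ of $F_4$ have no partner with the same class. The zero and regular orbits, and $A_2$, $\tilde A_2$, $F_4(a_2)$ in $F_4$, are special. They have partners and primitive classes, so their fibers are dual to those of their partners.

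The other orbits are in the table below. The orbits $B_3$ and $C_3$ are partners, and each of the rest is its own partner. Put $M=[N^{\max}:N^{\min}]$ and $m=[N_\bO:N^{\min}]$. We list the pairs $(G_\nu,\bO')$ with $w\in\KL_{G_\nu}(\bO')$ that represent the nonzero classes of $N^{\max}/N^{\min}$. Dynkin indices are in parentheses, and a star marks the non-special orbits.
{\small\[
\begin{array}{c|l|c|l|c|c}
G&\bO&w&G_\nu:\ \bO'&M&m\\\hline
G_2&\tilde A_1^*\ (3)&-1&A_1+\tilde A_1:\text{reg }(4)&4&1\\
&G_2(a_1)\ (4)&A_2&A_2:\text{reg }(4)&3&3\\\hline
F_4&\tilde A_1\ (2)&2A_1&2A_1:\text{reg }(2)&2&2\\
&A_1+\tilde A_1\ (3)&-1&B_4:[3,2^2,1^2]\ (3);\ \ C_3+A_1:[2^3]\times[2]\ (4)&16&4\\
&(\tilde A_2+A_1)^*\ (9)&A_2+\tilde A_2&A_2+\tilde A_2:\text{reg }(12)&9&1\\
&C_3(a_1)^*\ (11)&A_3+\tilde A_1&B_4:[5,2^2]\ (11);\ \ C_3+A_1:[4,2]\times[2]\ (12);&8&2\\
&&&A_3+\tilde A_1:\text{reg }(12)&&\\
&F_4(a_3)\ (12)&D_4(a_1)&B_4:[5,3,1]\ (12)&4&4\\
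&B_3\ (28)&D_4&B_4:[7,1^2]\ (28)&4&4\\
&C_3\ (35)&C_3+A_1&C_3+A_1:\text{reg }(36)&4&1\\
&F_4(a_1)\ (60)&B_4&B_4:\text{reg }(60)&2&2
\end{array}
\]}%
By Theorem~\ref{thm:aut} and (N3), a class lies in $N_\bO$ exactly when the two Dynkin indices agree. To count these classes in $F_4$, note that $T$ has three involutions with centralizer $B_4$ and twelve with centralizer $C_3+A_1$. The group $W$ permutes the first three through $W/W(D_4)=S_3$. The classes $-1$, $D_4(a_1)$ and $D_4$ fix all three. The classes $A_3+\tilde A_1$ and $B_4$ fix one, and $C_3+A_1$ fixes none. This gives the last column.

For the starred orbits $m^2<M$, so \eqref{eq:nec} fails. For $B_3$ and $C_3$ the lattices are maximal and minimal, hence dual. For $A_1+\tilde A_1$, the lattices $N_\bO^\sharp$ and $N_{\bO^\vee}$ both give $W$-stable subgroups of order $4$ in $T^\vee[2]$. There is only one such subgroup, so they agree. In the four remaining rows the lattice is maximal, and $\ker\rho=N^{\min}$ by Corollary~\ref{cor:local}(3).
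\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(2) and (3)]
In types B and C, the generic parabolic fiber of a fixed topological type is connected by \cite{WWW24}.

For $G_2$ and $F_4$, we count the orbits of $\rho(N_\bO)$ on $\mu_P^{-1}(e)$. By \cite{BM83}, the permutation representation of $A(\bO)$ on this set is
\[
\bigoplus_\psi\psi\otimes\operatorname{Hom}_{W_L}(\operatorname{sgn},E_{\bO,\psi}),
\]
where $E_{\bO,\psi}$ is the Springer representation. The trivial representation occurs once. Every Richardson orbit other than $G_2(a_1)$, $F_4(a_1)$ and $F_4(a_3)$ is even and comes from a single conjugacy class of Levi subgroups. So $\deg\mu_P=1$ for those orbits.

For $F_4(a_1)$, the map $\rho$ is onto $A(\bO)=S_2$. For $G_2(a_1)$, its image is $\ZZ/3\subset S_3$, and the sign character of $S_3$ does not occur in the Springer correspondence. So in both cases there is one orbit.

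For $F_4(a_3)$, the image is a Klein subgroup of $S_4$ whose three involutions are conjugate. It is therefore the normal one. The nontrivial irreducible representations of $S_4$ with invariants under it are the sign character and the two-dimensional representation. The first does not occur in the Springer correspondence, and the second corresponds to $\wedge^2\ft$ \cite[\S\S13.2--13.3]{Car85}. So the number of orbits is
\[
1+2\dim\operatorname{Hom}_{W_L}(\operatorname{sgn},\wedge^2\ft).
\]
The possible types of $L$ are $B_2$, $A_2+\tilde A_1$ and $\tilde A_2+A_1$. A sign vector in $\wedge^2\ft$ is divisible by every simple coroot of $L$. So the number is $3$ for $B_2$, and $1$ for the other two.
\end{proof}

\end{document}
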